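\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}{Question}
\renewcommand{\thequestion}{\Alph{question}}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\pr}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\Rows}{\mathsf R}
\newcommand{\Cols}{\mathsf C}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title[Invertibility for arbitrary profiles]{Invertibility of structured random matrices\\ with an arbitrary profile}
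\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study $n\times n$ random matrices with independent entries, with no assumption on which entries are random or on their distributions. Let $p_{ij}$ be the probability that the $(i,j)$ entry differs from an independent copy of itself. Our main result is that, up to a polynomially small error in probability, the rank of the matrix stochastically dominates the matching number of the random bipartite graph with edge probabilities $cp_{ij}/\log^5 n$. With edge probabilities $p_{ij}$, the reverse domination holds after a suitable deterministic shift. Hence, for every pattern of random entries, invertibility under all shifts is equivalent to the survival of a perfect matching under bond percolation, up to a polylogarithmic factor in the percolation parameter.

For entries with bounded densities we also find the size of the smallest singular value under the worst shift of large polynomial norm. It is $n^{-\Theta(D)}$ up to polynomial factors, where $D$ is an explicit combinatorial parameter of the pattern. For such entries this gives a necessary and sufficient condition for a polynomial lower bound, answering a question of Cook.
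\end{abstract}

\maketitle

\section{Introduction}

The letters $C,c,c_0,\dots$ stand for positive absolute constants, and those without a subscript may change from line to line. We write $f=O(g)$ if $|f|\le Cg$, and $f\asymp g$ if $f=O(g)$ and $g=O(f)$. In statements about sequences of matrices, implied constants may depend on parameters that are held fixed as $n\to\infty$.

\subsection{Background}

Write $\|M\|=s_1(M)\ge\dots\ge s_n(M)$ for the singular values of an $n\times n$ complex matrix $M$. For random $M$ one wants to know whether $s_n(M)$ is likely to be positive, and if so, how large it is.

Both problems are well understood for iid entries. Koml\'os \cite{Kom} showed that a matrix of independent signs is invertible with high probability. Kahn, Koml\'os and Szemer\'edi \cite{KKS} proved that the exceptional probability is exponentially small, and Tikhomirov \cite{Tik20} found the exponential rate. Rudelson and Vershynin \cite{RV} obtained the optimal lower tail for $s_n$. Polynomial lower bounds that survive the addition of a deterministic matrix are due to Sankar, Spielman and Teng \cite{SST} in the Gaussian case and to Tao and Vu \cite{TV08} in general. Bounds of this last kind are needed in smoothed analysis and in proofs of the circular law.

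In many models the randomness occupies only a prescribed set of positions, such as a band or the edges of a network. The purpose of this paper is to determine how invertibility depends on that set.

\subsection{A general class of matrices}

\begin{definition}[Structured random matrix]\label{def:model}
A \emph{structured random matrix} is an $n\times n$ matrix $M=(m_{ij})$ with independent complex entries, some of which may be deterministic. Its \emph{profile at scale} $\sigma\ge0$ is the matrix $p(\sigma)$ with entries
\[
p_{ij}(\sigma)=\pr\big(|m_{ij}-m'_{ij}|>\sigma\big),
\]
where $m'_{ij}$ is an independent copy of $m_{ij}$.
\end{definition}

The profile does not change when a deterministic matrix is added to $M$. The definition contains the model of Cook \cite{Cook}, namely
\begin{equation}\label{eq:cook}
M=A\circ X+B=(a_{ij}\xi_{ij}+b_{ij}),
\end{equation}
where $a_{ij}\in[0,1]$ and $b_{ij}\in\C$ are deterministic and the $\xi_{ij}$ are iid copies of a centered variable $\xi$ of unit variance. We consider two questions. The second is Question B of \cite{Cook}, and the first is its qualitative form.

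\begin{question}\label{q:A}
For which profiles is $M+B$ invertible with high probability for every deterministic $B$?
\end{question}

\begin{question}\label{q:B}
Fix $\gamma>0$. For which $A$ and $\xi$ are there constants $\alpha,\beta>0$ such that
\begin{equation}\label{eq:QB}
\sup_{\|B\|\le n^\gamma}\pr\big(s_n(A\circ X+B)\le n^{-\beta}\big)=O(n^{-\alpha})\,?
\end{equation}
\end{question}

We identify a set of matrix positions with a bipartite graph on the rows and columns, and write $\nu(H)$ for the largest size of a matching in a graph $H$. A matrix supported on $H$ has rank at most $\nu(H)$. Equality holds if its entries on $H$ are independent indeterminates \cite{Edm}, and this settles Question \ref{q:A} for distributions without atoms.

When there are atoms, the support is itself random. For $p\in[0,1]^{n\times n}$, let $\Gamma(p)$ be the random graph that contains each pair $(i,j)$ independently with probability $p_{ij}$.

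\begin{observation}\label{obs}
For every structured random matrix $M$ there is a deterministic $B$ such that
\[
\pr\big(\rank(M+B)<r\big)\ge \pr\big(\nu(\Gamma(p(0)))<r\big)\qquad\text{for all }r.
\]
\end{observation}

Indeed, let $-b_{ij}$ be a heaviest atom of $m_{ij}$, or any number if there is none. Then $m_{ij}+b_{ij}$ vanishes with probability at least $\pr(m_{ij}=m_{ij}')=1-p_{ij}(0)$.

Degree conditions do not detect this obstruction. Goel, Kapralov and Khanna \cite[Section 4]{GKK} constructed regular bipartite graphs of degree $n^{1/2-o(1)}$ in which deleting each edge with probability $1/2$ is likely to destroy every perfect matching.

\subsection{Previous results}

When every entry is uniformly non-degenerate, the singularity probability is exponentially small by work of Bourgain, Vu and Wood \cite{BVW}. Hunter, Kwan and Sauermann \cite{HKS} gave a different proof, which also applies to the permanent. For $s_n$ in this setting, see Livshyts, Tikhomirov and Vershynin \cite{LTV}.

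Results that allow many deterministic entries have relied on expansion. Rudelson and Zeitouni \cite{RZ} bounded $s_n$ for Gaussian matrices with a dense, ``broadly connected'' profile. Cook \cite{Cook} treated general entries for such profiles, and proved \eqref{eq:QB} for dense super-regular profiles. He also asked for a version at density $(\log n)^{O(1)}/n$. Earlier he had shown that unshifted sign matrices with a sufficiently expanding support are invertible \cite{Cook17}. For sparse noise with a \emph{random} support, see \cite{TV08,SSZ}.

For general profiles, the known estimates concern diagonal shifts. Cook \cite{Cook} proved a polynomial bound when $B$ is diagonal with entries of order $\sqrt n$. Tikhomirov \cite{Tik23} bounded $s_n(A\circ X-zI)$ for sparse $A$ and entries with bounded density. Han and Song \cite{HS} found the limiting eigenvalue distribution for very general profiles, under a continuity condition on $\xi$, and showed that their theorem can fail when $\xi$ has an atom. Discrete entries have been handled for band matrices by using their geometry \cite{Han}.

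\subsection{New results}

Our main result is a converse to Observation \ref{obs}. To state it in quantitative form, put
\[
\vol_r(M)=\Big(\sum_{|I|=|J|=r}|\det M_{I,J}|^2\Big)^{1/2}.
\]
Thus $\vol_n(M)=|\det M|$, and $\vol_r(M)=0$ exactly when $\rank M<r$.

\begin{theorem}[Main result]\label{thm:main}
Let $M$ be an $n\times n$ structured random matrix. For all $1\le r\le n$, $\sigma\ge0$ and $k\ge\log(4n)$,
\[
\pr\big(\vol_r(M)\le e^{-3k}(\sigma/2)^r\big)\le \pr\big(\nu(\Gamma(ck^{-5}p(\sigma)))<r\big)+e^{-k}.
\]
\end{theorem}

Let $\pi(p)$ be the probability that $\Gamma(p)$ has no perfect matching. Taking $r=n$ and $p=p(0)$, we obtain
\begin{equation}\label{eq:sandwich}
\pi(p)\;\le\;\sup_B\,\pr\big(\det(M+B)=0\big)\;\le\;\pi(ck^{-5}p)+e^{-k}.
\end{equation}
With $k$ a multiple of $\log n$, this answers Question \ref{q:A} for all profiles and all distributions, up to a factor $O(\log^5n)$ in the percolation parameter. The event counted by $\pi$ is the presence of an $s\times t$ block of zeros with $s+t>n$. So \eqref{eq:sandwich} says that all the arithmetic cancellations that can make a discrete matrix singular are dominated by zero blocks in a somewhat sparser matrix.

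\begin{remark}[The smallest singular value]\label{rem:exp}
On the event $\|M\|\le L$ we have $s_n(M)\ge|\det M|/L^{n-1}$, so Theorem \ref{thm:main} gives an exponential lower bound on $s_n(M)$. Little more is true in this generality. Take independent signs on diagonal blocks of size $\log^7n$. The right side of \eqref{eq:sandwich} is then $o(1)$. But by Theorem \ref{thm:depth}(b) below, some shift of polylogarithmic norm forces $s_n\le\exp(-cn/\log^7n)$.
\end{remark}

We deduce Theorem \ref{thm:main} from a comparison that loses only a constant factor, and in which vertices are percolated as well as edges.

\begin{definition}[Mixed percolation]\label{def:mixed}
Let $\delta\in(0,1)$ and $\mu\in[0,\infty)^{n\times n}$. Declare each row and each column \emph{dormant} independently with probability $\delta$. Then include each pair $(i,j)$ whose ends are not both dormant independently with probability $1-e^{-\mu_{ij}}$. We denote the resulting random graph by $H(\delta,\mu)$.
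\end{definition}

\begin{theorem}[Comparison with mixed percolation]\label{thm:mixed}
There is a constant $c_1\in(0,1)$ such that for every structured random matrix $M$, all $1\le r\le n$, $\sigma\ge0$ and $\delta,\eps\in(0,1)$,
\[
\pr\big(\vol_r(M)\le\eps^3(\sigma/2)^r\big)\le\pr\big(\nu(H(\delta,c_1\delta^4p(\sigma)))<r\big)+2\eps^2.
\]
\end{theorem}

\begin{remark}[Permanents, and the dense case]
Theorems \ref{thm:main} and \ref{thm:mixed} hold with the same proofs if determinants are replaced by permanents. Suppose for instance that all $p_{ij}(0)$ are bounded below, and take $\delta=1/8$. Outside an event of exponentially small probability, fewer than $n/4$ rows and $n/4$ columns are dormant. The available pairs then contain two disjoint complete balanced bipartite graphs, each on about half of the rows, which together cover all vertices. So Theorem \ref{thm:mixed} recovers the exponential bounds of \cite{KKS,BVW} for singularity, and that of \cite{HKS} for the vanishing of the permanent.
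\end{remark}

We turn to Question \ref{q:B}. For a graph $G$ and a set $U$ of columns, let $N(U)$ be the set of rows adjacent to $U$.

\begin{definition}[Depth]\label{def:depth}
The \emph{depth} $D(G)$ is the supremum of the lengths $\ell$ of chains of column sets
\[
\varnothing=U_0\subseteq U_1\subseteq\dots\subseteq U_\ell\qquad\text{with}\qquad |U_s|>|N(U_{s-1})|\quad(1\le s\le\ell).
\]
\end{definition}

By Hall's theorem, $D(G)\le n$ if $G$ has a perfect matching, and $D(G)=\infty$ otherwise. The complete graph has depth $1$, and the broadly connected and super-regular profiles of \cite{RZ,Cook} have bounded depth. A periodic band of width $w$ has depth $\asymp n/w$.

\begin{theorem}[The smallest singular value under the worst shift]\label{thm:depth}
Let $G$ be a graph of depth $D$, and let $L\ge1$.
\begin{enumerate}
\item[(a)] Suppose that $D<\infty$. Let $M$ be a structured random matrix such that, for some $\tau,\rho\in(0,1]$,
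\[
\sup_{z\in\C}\pr(|m_{ij}-z|\le\tau)\le\rho\qquad\text{for all }(i,j)\in G.
\]
Then
\[
\pr\Big(s_n(M)<\Big(\frac{\tau}{8n^6L}\Big)^{3D+1},\ \|M\|\le L\Big)\le 8n^2\rho.
\]
\item[(b)] For every integer $1\le\ell\le D$ there is a matrix $B$ with $\|B\|\le L$ such that every matrix $Y$ supported on $G$ satisfies
\[
s_n(Y+B)\le L\,(\|Y\|/L)^{\ell}.
\]
\end{enumerate}
\end{theorem}

Part (a) applies to distributions with bounded density on $\R$ or $\C$, and also to discrete noise that is uniform on a grid of $n^3$ points. For continuous distributions we get a complete answer to Question \ref{q:B} when $\gamma>1$.

\begin{corollary}[Profiles with a polynomial bound]\label{cor:B}
Suppose that $\sup_z\pr(|\xi-z|\le t)=O(t^\kappa)$ for some $\kappa>0$, and fix $\gamma>1$. A sequence of matrices $A=A_n$ as in \eqref{eq:cook} satisfies \eqref{eq:QB} for some $\alpha,\beta>0$ if and only if there is a constant $K$ such that, for all large $n$, the graph
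\[
G_K=\{(i,j):a_{ij}\ge n^{-K}\}
\]
has depth at most $K$.
\end{corollary}

\begin{remark}[Sparse profiles]
A graph of maximum degree $d$ has depth at least $\log n/\log(d+1)$. So for bounded entries and any $\gamma>0$, Theorem \ref{thm:depth}(b) shows that \eqref{eq:QB} fails for \emph{every} profile with $n^{o(1)}$ random entries in each row and column. A polynomial bound at the polylogarithmic degrees considered in \cite{Cook} therefore requires smaller shifts.
\end{remark}

\begin{remark}[What remains open]
We expect that the factor $k^{-5}$ and the error $e^{-k}$ can be removed from \eqref{eq:sandwich}. We also expect an analogue of Theorem \ref{thm:depth}(a) for distributions with large atoms, in terms of the depth of the percolated graph. We prove neither statement. For such distributions our general bound on $s_n$ is the exponential one of Remark \ref{rem:exp}.
\end{remark}

\subsection{Ideas of the proof}

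\subsubsection*{Replacing a row by a mixture}
A sum of independent terms is much less concentrated than a thinned version of itself, provided that many terms contribute. Inequalities of this kind go back to Hal\'asz \cite{Hal}, and they drive the arguments of \cite{KKS,TV06,HKS}. We prove a version that has no hypothesis on the coefficients and is an exact convex combination. A random row is dominated by a row which, with probability $\delta$, is a thinned copy of itself, and with probability $1-\delta$ is a sparse \emph{Gaussian} vector. Since the weights add up to one, the inequality can be applied $2n$ times, once to each row and column, with no accumulated loss. At the end, every entry is Gaussian unless its row and its column both took the first branch. This gives Theorem \ref{thm:mixed}. The domination is in the sense of Laplace transforms, an ordering that Koehler and Leung \cite{KL} used for Gaussian permanents.

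\subsubsection*{Removing the dormant vertices}
By K\H onig's theorem, a graph has no large matching exactly when it misses a large rectangle. For rectangles in which the profile is sparse, we compare mixed percolation with bond percolation by a differential inequality, in the manner of Aizenman and Grimmett \cite{AG}. Any other rectangle contains a highly connected piece, by an argument of Mader \cite{Mad}. As in \cite{GKK}, cut counting shows that such a piece is very likely to withstand percolation. There are too many pieces for a union bound, but linear programming duality selects at most $2n$ of them that suffice.

\subsubsection*{Invertibility from bounded depth}
For Theorem \ref{thm:depth} we first show that $M$ is unlikely to be made singular by any small perturbation supported on $G$. On that event, $M^{-1}$ has bounded entries after a diagonal scaling compatible with $G$. These two steps are related to Demmel's estimates for neighborhoods of hypersurfaces \cite{Dem} and to the work of Doyle \cite{Doy} and Rump \cite{Rum} on the structured distance to singularity. We then show that the scaling factors fall into at most $D$ clusters, and that the gaps between the clusters can be closed.

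\subsection{Organization of the paper}
Section \ref{sec:prelim} contains the anti-concentration estimates, and Section \ref{sec:mixed} proves Theorem \ref{thm:mixed}. Sections \ref{sec:sparse} and \ref{sec:dense} treat sparse and dense rectangles, and the proof of Theorem \ref{thm:main} is completed in Section \ref{sec:finish}. Section \ref{sec:depth}, which is independent of the others, proves Theorem \ref{thm:depth} and Corollary \ref{cor:B}.

\subsection{Notation}
The rows $\Rows$ and the columns $\Cols$ are two disjoint copies of $\{1,\dots,n\}$, and $V=\Rows\cup\Cols$. A graph is a subset of $\Rows\times\Cols$. For weights $p=(p_e)$ and a set $F$ of pairs, $p(F)=\sum_{e\in F}p_e$. For a vertex set $W$, $p(W)$ is the total weight of the pairs with both ends in $W$. We write $v\cdot x=\sum_jv_jx_j$ for $v,x\in\C^n$, and $\|\cdot\|_\HS$ for the Hilbert--Schmidt norm.

The characteristic function of a complex random variable $Y$ is $\widehat Y(t)=\E e^{2\mathrm i\re(tY)}$, $t\in\C$. The letter $g$, with or without subscripts, denotes independent complex Gaussian variables with density $\pi^{-1}e^{-|z|^2}$. Thus
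\begin{equation}\label{eq:gauss}
\widehat g(t)=e^{-|t|^2},\qquad \E e^{-s|g|^2}=\frac1{1+s}\quad(s\ge0),\qquad \E|g|^{-1}=\sqrt\pi<2.
\end{equation}

\section{Preliminaries}\label{sec:prelim}

\subsection{An ordering of random vectors}

For random vectors $X,Y$ in $\C^n$, write $X\succeq Y$ if
\[
\E e^{-|v\cdot X|^2}\le\E e^{-|v\cdot Y|^2}\qquad\text{for all }v\in\C^n.
\]
If $X$ has independent coordinates, then by \eqref{eq:gauss} and Fubini's theorem
\begin{equation}\label{eq:fourier}
\E e^{-|v\cdot X|^2}=\E\prod_{j=1}^n\widehat X_j(gv_j).
\end{equation}
The next lemma follows at once.

\begin{lemma}[Fourier domination]\label{lem:fourier}
Suppose that $X$ and $Y$ have independent coordinates, that each $\widehat Y_j$ is real, and that $|\widehat X_j|\le\widehat Y_j$ everywhere. Then $X\succeq Y$.
\end{lemma}

A \emph{Poisson sum} with rate $\mu\ge0$ and jump $\zeta$ is a sum of a Poisson$(\mu)$ number of independent copies of $\zeta$. We always require that $\zeta$ is symmetric and that $\pr(|\zeta|\ge1)\ge1/3$. The jump $\zeta=g$ is allowed, since $\pr(|g|\ge1)=1/e$. The characteristic function of the Poisson sum is
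\[
e^{-\mu\psi_\zeta(t)},\qquad\text{where}\quad\psi_\zeta(t)=1-\widehat\zeta(t)=2\,\E\sin^2\re(t\zeta).
\]

\begin{lemma}[Reduction to Poisson sums]\label{lem:poisson}
Let $m,m'$ be iid and let $p=\pr(|m-m'|>1)$. There is a Poisson sum $Y$ of rate $p/2$ with $|\widehat m|\le\widehat Y$.
\end{lemma}

\begin{proof}
We may assume that $p>0$. Let $\zeta$ have the law of $m-m'$ conditioned on $|m-m'|>1$. Then
\[
|\widehat m(t)|^2=1-2\,\E\sin^2\re(t(m-m'))\le1-p\psi_\zeta(t)\le e^{-p\psi_\zeta(t)}.\qedhere
\]
\end{proof}

\subsection{Anti-concentration for Poisson sums}

The following inequality is the basis of Theorems \ref{thm:main} and \ref{thm:mixed}.

\begin{proposition}[Domination by a mixture]\label{prop:split}
There is a constant $c_0\in(0,1)$ with the following property. Let $\delta\in(0,1)$ and $q=c_0\delta^2$. Let $Y,Y',Z$ be vectors of independent Poisson sums, where
\begin{itemize}
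\item $Y_j$ has rate $\mu_j$ and jump $\zeta_j$;
\item $Y'_j$ has rate $q\mu_j$ and jump $\zeta_j$;
\item $Z_j$ has rate $q\mu_j$ and jump $g$.
\end{itemize}
Then for every $v\in\C^n$,
\[
\E e^{-|v\cdot Y|^2}\le\delta\,\E e^{-|v\cdot Y'|^2}+(1-\delta)\,\E e^{-|v\cdot Z|^2}.
\]
\end{proposition}

\begin{proof}
Put
\[
\psi(t)=\sum_j\mu_j\psi_{\zeta_j}(tv_j),\qquad\Psi=\max_{|t|\le1}\psi(t),\qquad\phi=\sqrt\psi.
\]
The function $\phi$ is continuous and even, and $\phi(0)=0$. It is subadditive, by Minkowski's inequality and the bound $|\sin(a+b)|\le|\sin a|+|\sin b|$. Let $m=\lceil e/\delta\rceil$ and $\vartheta=(3m)^{-2}$, so that $\vartheta\ge\delta^2/144$.

We first show that
\begin{equation}\label{eq:level}
\pr(\psi(g)\le s)\le\delta\,\pr(\vartheta\psi(g)\le s)\qquad\text{for }0<s\le\vartheta\Psi.
\end{equation}
Let $u=\sqrt s$ and $S=\{t:\phi(t)\le u\}$. Since $3mu\le\sqrt\Psi$, the intermediate value theorem gives points $t_0,\dots,t_{m-1}$ in the closed unit disc with $\phi(t_a)=3au$. On $t_a+S$ we have $|\phi-3au|\le u$. These $m$ translates are therefore disjoint and contained in $\{\phi\le3mu\}=\{\vartheta\psi\le s\}$. As $S=-S$,
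\[
\pr(g\in t_a+S)=e^{-|t_a|^2}\,\E\big[1_S(g)\cosh(2\re(\bar t_ag))\big]\ge e^{-1}\,\pr(g\in S).
\]
Summing over $a$ gives \eqref{eq:level}.

For $s>\vartheta\Psi$ we use instead the bound $\pr(\psi(g)\le s)\le\delta\,\pr(\vartheta\psi(g)\le s)+1-\delta$, which holds because $\vartheta\le1$. Integrating the two bounds against $e^{-s}\,ds$ yields
\begin{equation}\label{eq:halasz}
\E e^{-\psi(g)}\le\delta\,\E e^{-\vartheta\psi(g)}+(1-\delta)e^{-\vartheta\Psi}.
\end{equation}

Next we bound $\Psi$ from below. The average of $2\sin^2\re(tw)$ over the disc $|t|\le1$ is a continuous function of $w$ that is positive for $w\ne0$. It is asymptotic to $|w|^2/2$ at zero and tends to $1$ at infinity, so it is at least $c\min(1,|w|^2)$. Since $\pr(|\zeta_j|\ge1)\ge1/3$, averaging $\psi$ over the disc gives
\[
\Psi\ge c'\sum_j\mu_j\min(1,|v_j|^2)
\]
for an absolute constant $c'\in(0,1)$. Take $c_0=c'/144$, so that $q\le c'\vartheta\le\vartheta$.

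Finally, write $Z_j=\sqrt{N_j}\,g_j$, where the $N_j$ are independent Poisson$(q\mu_j)$ variables. By \eqref{eq:gauss} and the inequality $1/(1+x)\ge e^{-x}$,
\[
\E e^{-|v\cdot Z|^2}=\E\frac1{1+\sum_jN_j|v_j|^2}\ge\exp\Big(-q\sum_j\mu_j\big(1-e^{-|v_j|^2}\big)\Big)\ge e^{-\vartheta\Psi}.
\]
By \eqref{eq:fourier}, we also have $\E e^{-|v\cdot Y|^2}=\E e^{-\psi(g)}$ and $\E e^{-|v\cdot Y'|^2}=\E e^{-q\psi(g)}\ge\E e^{-\vartheta\psi(g)}$. Substituting these three relations in \eqref{eq:halasz} completes the proof.
\end{proof}

\section{Invertibility from mixed percolation}\label{sec:mixed}

Fix $r$ and a parameter $\omega>0$. For a random matrix $M$ put
\[
\Phi(M)=\E\,\frac1{1+\omega\vol_r(M)^2}.
\]

\begin{lemma}[Replacement of a row or column]\label{lem:replace}
Let $X$ be a row or column of $M$ that is independent of the other entries. Let $M'$ be obtained by replacing $X$ with a vector $Y$, also independent of the other entries. If $X\succeq Y$, then $\Phi(M)\le\Phi(M')$.
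\end{lemma}

\begin{proof}
Condition on the other entries, and denote the value of the row or column by $x$. Each minor is either constant or a linear form in $x$. Hence $1+\omega\vol_r^2=b+\sum_s|v_s\cdot x|^2$ for some $b\ge1$ and vectors $v_s$. By \eqref{eq:gauss},
\[
\frac1{b+\sum_s|v_s\cdot x|^2}=\frac1b\,\E e^{-|v\cdot x|^2},\qquad\text{where }v=b^{-1/2}\sum_sg_sv_s.
\]
Now apply $X\succeq Y$ for each value of $v$, and average.
\end{proof}

Applying Lemmas \ref{lem:fourier} and \ref{lem:replace} to one row at a time, we see that for matrices $M=(m_e)$ and $Y=(y_e)$ with independent entries,
\begin{equation}\label{eq:mono}
|\widehat m_e|\le\widehat y_e\ \text{ for all }e\qquad\Longrightarrow\qquad\Phi(M)\le\Phi(Y).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:mixed}]
The case $\sigma=0$ follows from the others by letting $\sigma\downarrow0$. By scaling we may then assume that $\sigma=1$. Write $p=p(1)$ and $q=c_0\delta^2$, and set $c_1=c_0^2/2$.

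By Lemma \ref{lem:poisson} and \eqref{eq:mono}, we have $\Phi(M)\le\Phi(Y)$ for a matrix $Y$ of independent Poisson sums with rates $p_e/2$.

We now visit the $2n$ rows and columns in turn. At each visit we multiply the rates in that row or column by $q$, and toss an independent coin. With probability $\delta$ we declare the row or column dormant and leave its jumps unchanged. Otherwise we change all its jumps to $g$. Given the earlier coins, the current matrix has independent entries that are Poisson sums. So Proposition \ref{prop:split} and Lemma \ref{lem:replace} show that the mean of $\Phi$ over the coins does not decrease at any visit.

After the last visit, entry $e$ has rate $q^2p_e/2=c_1\delta^4p_e$. Its jump is $g$ unless both ends of $e$ are dormant. By \eqref{eq:mono}, we do not decrease $\Phi$ by setting to zero the entries with two dormant ends. Thus
\[
\Phi(M)\le\Phi(Z),\qquad Z=(\sqrt{N_e}\,g_e),
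\]
where the nonnegative integers $N_e$ are independent of the Gaussians, and $H=\{e:N_e\ge1\}$ has the law of $H(\delta,c_1\delta^4p)$.

Condition on the $N_e$, and suppose that $H$ contains a matching of size $r$. By \eqref{eq:mono} again, we may replace $Z$ by the matrix with entries $g_e$ on this matching and zeros elsewhere. The conditional value of $\Phi$ is therefore at most
\[
\E\frac1{1+\omega|g_1\cdots g_r|^2}\le\omega^{-1/2}\,\E|g_1\cdots g_r|^{-1}\le2^r\omega^{-1/2}.
\]
Taking $\omega=4^r\eps^{-4}$, we get $\Phi(M)\le\pr(\nu(H)<r)+\eps^2$. On the event $\vol_r(M)\le\eps^32^{-r}$ we have $(1+\omega\vol_r(M)^2)^{-1}\ge1-\eps^2$. So this event has probability at most $\Phi(M)+\eps^2$.
\end{proof}

\section{From mixed to bond percolation: Sparse rectangles}\label{sec:sparse}

In this section and the next we fix $r,\sigma,k$ as in Theorem \ref{thm:main} and write $p=p(\sigma)$. We set
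\begin{equation}\label{eq:param}
\delta=\frac1{2^{10}k},\qquad\theta=\frac{c_1}8\Big(\frac\delta e\Big)^4,\qquad\lambda=\frac{2^{10}k}\theta,\qquad\mu=\theta p.
\end{equation}
Then $\lambda=Ck^5$ and $\delta\lambda\ge\theta\lambda=2^{10}k$.

A \emph{large rectangle} is a set $I\times J\subseteq\Rows\times\Cols$ with $|I|+|J|>2n-r$. By K\H onig's theorem, $\nu(H)<r$ if and only if $H$ is disjoint from some large rectangle. We call $I\times J$ \emph{sparse} if
\[
p(W)\le\lambda|W|\qquad\text{for all }W\subseteq I\cup J.
\]

\subsection{Splitting the graph}

For $w\in[0,\infty)^V$, let $H[w]$ be the union of independent random stars, one at each vertex. The star at $v$ contains each pair $e\ni v$ independently with probability $1-e^{-w_v\mu_e}$. When $w$ is random, we sample it first.

Let $P_v$ be Poisson$(1)$ and let $\beta_v$ be Bernoulli$(1-\delta)$, all independent. Let $H_1=H[P]$ and $H_2=H[\beta]$, sampled independently.

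\begin{lemma}\label{lem:sprinkle}
We have $\pr\big(\nu(H(\delta/e,8\mu))<r\big)\le\pr\big(\nu(H_1\cup H_2)<r\big)$.
\end{lemma}

\begin{proof}
Let $f(w)=\pr(\nu(H[w])<r)$. Condition on all stars except the one at $v$. A matching uses at most one pair at $v$. So the conditional probability that $\nu<r$ is either $0$ or $e^{-w_v\mu(F)}$, where $F$ is the set of pairs at $v$ whose addition alone would create a matching of size $r$. Hence $f$ is convex and nonincreasing in each coordinate.

Let $w=P+\beta$, so that $H[w]$ has the law of $H_1\cup H_2$. We have $\pr(w_v=0)=\delta/e$ and $\E[w_v\mid w_v>0]\le2/(1-1/e)<4$. Put $\bar w_v=4\cdot1_{\{w_v>0\}}$. Conditioning on $\bar w$ and applying Jensen's inequality in each coordinate gives $\E f(\bar w)\le\E f(w)$. Finally, $H[\bar w]$ can be coupled to be a subgraph of $H(\delta/e,8\mu)$.
\end{proof}

\subsection{Interpolation}

\begin{proposition}[Sparse rectangles]\label{prop:sparse}
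The probability that $H_1$ is disjoint from some sparse large rectangle is at most $\pr\big(\nu(\Gamma(p/4\lambda))<r\big)$.
\end{proposition}

\begin{proof}
We run two independent processes. In the first, each vertex $v$ has a Poisson clock of rate $1$. Whenever it rings, we add each pair $e\ni v$ independently with probability $1-e^{-\mu_e}$. At time $1$ this produces $H_1$. In the second process, each pair $e$ is added at rate $\mu_e$.

Let $H_{s,t}$ be the union of the first graph at time $s$ and the second at time $t$. Let $f(s,t)$ be the probability that $H_{s,t}$ is disjoint from some sparse large rectangle. This function is smooth, since both processes are Markov chains with finitely many states.

Let $F$ be the intersection of all sparse large rectangles disjoint from $H_{s,t}$, with $F=\varnothing$ if there are none. Let $d(v)$ be the $\mu$-weight of the pairs of $F$ at $v$. Adding a single pair ends the event counted by $f$ exactly when that pair lies in $F$. A ring at $v$ adds a pair of $F$ with probability $1-e^{-d(v)}\ge\frac12\min(1,d(v))$. Therefore
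\[
-\partial_tf=\E\mu(F),\qquad-\partial_sf\ge\frac12\,\E\sum_v\min(1,d(v)).
\]
Let $W=\{v:d(v)\ge1\}$. Since $F$ is empty or lies in a sparse rectangle, its pairs inside $W$ have $\mu$-weight at most $\theta\lambda|W|$. Its other pairs have $\mu$-weight at most $\sum_{v\notin W}d(v)$. As $\theta\lambda\ge1$, we get
\[
\mu(F)\le\theta\lambda\sum_v\min(1,d(v)).
\]
It follows that $s\mapsto f\big(s,(1-s)/(2\theta\lambda)\big)$ is nonincreasing on $[0,1]$. Thus $f(1,0)\le f(0,1/(2\theta\lambda))$. In the graph $H_{0,1/(2\theta\lambda)}$ the pairs are present independently, with probabilities $1-e^{-p_e/2\lambda}\ge p_e/4\lambda$. The claim now follows from K\H onig's theorem.
\end{proof}

\section{From mixed to bond percolation: Dense rectangles}\label{sec:dense}

\subsection{Cores}

A \emph{core} is a set $W\subseteq V$ that is minimal under inclusion subject to
\[
|W|\ge2,\qquad p(W)\ge\lambda(|W|-1).
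\]
If $I\times J$ is not sparse, then $I\cup J$ contains a core. For $S\subseteq W$, let $\partial S$ be the set of pairs joining $S$ to $W\setminus S$.

\begin{lemma}[Structure of cores]\label{lem:core}
Let $W$ be a core. Then $p(\partial S)\ge\lambda$ for every nonempty $S\subsetneq W$. Moreover, the pairs in $W$ can be oriented so that the total weight leaving each vertex is at most $2\lambda$.
\end{lemma}

\begin{proof}
By minimality, $p(S)\le\lambda(|S|-1)$ for every nonempty $S\subsetneq W$. Hence
\[
p(\partial S)=p(W)-p(S)-p(W\setminus S)\ge\lambda.
\]
Since $p_e\le1<\lambda$, we have $|W|\ge3$. The identity $\sum_{v\in W}p(W\setminus\{v\})=(|W|-2)p(W)$ then gives $p(W)\le\lambda|W|$. So every nonempty subset of $W$ has a vertex whose weighted degree within that subset is at most $2\lambda$. Remove such vertices one at a time, and orient each pair away from the end that is removed first.
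\end{proof}

Write $p_W$ for the restriction of $p$ to the pairs in $W$. Call a core $W$ \emph{good} if, for all $I\subseteq\Rows$ and $J\subseteq\Cols$,
\begin{equation}\label{eq:good}
H_2\cap(I\times J)=\varnothing\quad\Longrightarrow\quad p_W(I\times J)\le p_W(I^c\times J^c).
\end{equation}

We will use the cut counting theorem of Karger and Stein \cite{KS}. It states that if every cut of a weighted graph on $N$ vertices has weight at least $\lambda$, then for each integer $a\ge1$ there are at most $N^{2a}$ cuts of weight at most $a\lambda$. Here a cut is an unordered partition into two nonempty sets. We also use Chernoff's bound. If $X$ is a sum of independent variables with values in $[0,b]$, then
\begin{equation}\label{eq:chernoff}
\pr(X\ge x)\le\exp\big((2\,\E X-x)/b\big),
\end{equation}
because $e^y\le1+2y$ on $[0,1]$.

\begin{lemma}[Cores are likely to be good]\label{lem:good}
Each core is good with probability at least $1-e^{-2k}$.
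\end{lemma}

\begin{proof}
Let $T=\{v:\beta_v=0\}$, which contains each vertex independently with probability $\delta$. Given $T$, the pairs $e$ not contained in $T$ belong to $H_2$ independently, with probabilities at least $1-e^{-\theta p_e}$.

Orient the core $W$ as in Lemma \ref{lem:core}, and put $b=8\delta\lambda$. Let $\mathcal G$ be the event that every vertex of $W$ sends weight at most $b$ into $T$. For a given vertex this weight has mean at most $2\delta\lambda$, and its summands lie in $[0,1]$. By \eqref{eq:chernoff},
\[
\pr(\mathcal G^c)\le2ne^{-4\delta\lambda}\le e^{-12k}.
\]

For $S\subseteq W$, let $F_S$ be the set of pairs of $\partial S$ whose row lies in $S$. Suppose that \eqref{eq:good} fails for $I,J$, and put $S=W\cap(I\cup J^c)$. Then $F_S$ consists of the pairs of $I\times J$ in $W$, and $\partial S\setminus F_S$ consists of the pairs of $I^c\times J^c$ in $W$. Thus
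\begin{equation}\label{eq:bad}
p(F_S)>p(\partial S)/2\qquad\text{and}\qquad H_2\cap F_S=\varnothing.
\end{equation}

Fix a set $S$ satisfying the first condition in \eqref{eq:bad}, and let $m=p(\partial S)$. Then $m>0$, so $m\ge\lambda$. Let $d^+(v)$ be the weight of the pairs of $F_S$ leaving $v$. On $\mathcal G$, the pairs of $F_S$ contained in $T$ have total weight at most
\[
X=\sum_{v\in W}1_{\{v\in T\}}\min(b,d^+(v)).
\]
This is a sum of independent variables in $[0,b]$, with $\E X\le\delta m\le m/16$. So $\pr(X\ge m/4)\le e^{-m/8b}$. If $\mathcal G$ holds and $X<m/4$, then the remaining pairs of $F_S$ have weight at least $m/4$. They are all absent from $H_2$ with conditional probability at most $e^{-\theta m/4}$. By \eqref{eq:param},
\[
\pr\big(\mathcal G\cap\{H_2\cap F_S=\varnothing\}\big)\le e^{-m/8b}+e^{-\theta m/4}\le2e^{-16km/\lambda}.
\]

For each integer $a\ge1$, there are at most $2(2n)^{2a+2}\le2e^{4ak}$ sets $S$ with $a\lambda\le p(\partial S)<(a+1)\lambda$. Hence the probability that $W$ is not good is at most
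\[
e^{-12k}+\sum_{a\ge1}4e^{-12ak}\le e^{-2k}.\qedhere
\]
\end{proof}

\subsection{Selecting the cores}

\begin{proposition}[Dense rectangles]\label{prop:dense}
Fix a value of $H_1$ that meets every sparse large rectangle. Then $\nu(H_1\cup H_2)\ge r$ with probability at least $1-2ne^{-2k}$.
\end{proposition}

\begin{proof}
For a pair $e$, let $\chi_e\in\R^V$ be the indicator of its two ends. For a core $W$, let $\chi_W=\sum_{e\subseteq W}p_e\chi_e$. Let $\mathcal X$ consist of the vectors $\chi_e$ with $e\in H_1$ and the vectors $\chi_W$ for all cores. Write $|\chi|=\frac12\sum_v\chi(v)$, so that $|\chi_e|=1$ and $|\chi_W|=p(W)>0$. Consider the linear program
\begin{equation}\label{eq:primal}
\text{maximize }\sum_{\chi\in\mathcal X}x_\chi|\chi|\quad\text{subject to}\quad x\ge0,\quad\sum_{\chi\in\mathcal X}x_\chi\chi(v)\le1\ \ (v\in V).
\end{equation}
Its dual is to minimize $\sum_vy_v$ over $y\ge0$ subject to
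\begin{equation}\label{eq:dual}
y\cdot\chi\ge|\chi|\qquad(\chi\in\mathcal X).
\end{equation}

We claim that the common value is at least $r$. Suppose that $y$ is dual feasible and $\sum_vy_v<r$. For $t\in(0,1)$ put $I_t=\{i\in\Rows:y_i<t\}$ and $J_t=\{j\in\Cols:y_j\le1-t\}$. Then
\[
\int_0^1\big(2n-|I_t|-|J_t|\big)\,dt\le\sum_vy_v<r,
\]
so some $I_t\times J_t$ is a large rectangle. On this rectangle $y_i+y_j<1$. By \eqref{eq:dual}, it contains no pair of $H_1$, and $I_t\cup J_t$ contains no core. It is therefore a sparse large rectangle disjoint from $H_1$, contrary to our hypothesis. This proves the claim.

Apart from nonnegativity, \eqref{eq:primal} has $2n$ constraints. So it has an optimal solution $x$ with at most $2n$ nonzero coordinates. We choose $x$ as a function of $H_1$ alone. By Lemma \ref{lem:good}, with probability at least $1-2ne^{-2k}$ all the cores used by $x$ are good. Suppose that this is so.

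Let $I\times J$ be disjoint from $H_1\cup H_2$, and let $y$ be the indicator of $I^c\cup J^c$. Then $y\cdot\chi_e\ge1$ for $e\in H_1$. For a good core,
\[
y\cdot\chi_W-|\chi_W|=p_W(I^c\times J^c)-p_W(I\times J)\ge0.
\]
Hence
\[
2n-|I|-|J|=\sum_vy_v\ge\sum_\chi x_\chi\,(y\cdot\chi)\ge\sum_\chi x_\chi|\chi|\ge r.
\]
So $H_1\cup H_2$ meets every large rectangle, and $\nu(H_1\cup H_2)\ge r$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}\label{sec:finish}

Apply Theorem \ref{thm:mixed} with $\eps=e^{-k}$ and with $\delta/e$ in place of $\delta$. By \eqref{eq:param}, the graph in that theorem is $H(\delta/e,8\mu)$. Lemma \ref{lem:sprinkle} and Propositions \ref{prop:sparse} and \ref{prop:dense} then give
\begin{align*}
\pr\big(\vol_r(M)\le e^{-3k}(\sigma/2)^r\big)
&\le\pr\big(\nu(H_1\cup H_2)<r\big)+2e^{-2k}\\
&\le\pr\big(\nu(\Gamma(p/4\lambda))<r\big)+(2n+2)e^{-2k}.
\end{align*}
Since $\lambda=Ck^5$ and $2n+2\le4n\le e^k$, the theorem follows. \qed

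\section{Invertibility from bounded depth}\label{sec:depth}

\subsection{Distance to the singular matrices}

\begin{lemma}[Neighborhood of a hypersurface]\label{lem:tube}
Let $f$ be a nonzero polynomial on $\C^N$ of degree at most one in each variable. Let $X$ have independent coordinates with $\sup_z\pr(|X_e-z|\le\tau)\le\rho$ for all $e$. Then
\[
\pr\big(f(x)=0\text{ for some $x$ with }\|x-X\|_\infty\le\tau/2N\big)\le8N\rho.
\]
\end{lemma}

\begin{proof}
Let $E_e$ be the set where $\partial_ef\ne0$ and $|f|\le\tau|\partial_ef|$. Each line parallel to the $e$th axis meets $E_e$ in a disc of radius $\tau$ or not at all. So $\pr(X+z\in E_e)\le\rho$ for every fixed $z\in\C^N$.

Let $f(x)=0$, and let $Z$ be uniform on the polydisc $\{\|z\|_\infty\le\tau/2\}$. We claim that
\begin{equation}\label{eq:lelong}
\sum_e\pr(x+Z\in E_e)\ge1.
\end{equation}
Put $S_e=Z_e\,\partial_ef(x+Z)/f(x+Z)$, which is defined almost surely. Condition on the coordinates other than $Z_e$. If $\partial_ef=0$, then $S_e=0$. Otherwise $S_e=Z_e/(Z_e-\zeta)$ for a constant $\zeta$, and this is integrable with a bound independent of $\zeta$. Averaging over circles shows that its conditional mean is $\pr(|Z_e|>|\zeta|)$. The inequality $|Z_e|>|\zeta|$ implies $|Z_e-\zeta|\le\tau$. Hence $\E S_e$ is real and at most $\pr(x+Z\in E_e)$.

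On the other hand, $\sum_eS_e=h'(1)/h(1)$, where $h(t)=f(x+tZ)$. The law of $Z$ is invariant under multiplication by a unimodular scalar. Averaging over this scalar and using the argument principle, we find that $\sum_e\E S_e$ is the expected number of zeros of $h$ in the unit disc. Since $h(0)=0$, this proves \eqref{eq:lelong}.

Let $Z'$ be uniform on the polydisc of radius $(1+1/N)\tau/2$, independent of $X$. Suppose that $X$ is within $\tau/2N$ of a zero $x$. Then the conditional density of $X+Z'$ is at least $(1+1/N)^{-2N}\ge1/8$ times the density of $x+Z$. So $\sum_e\pr(X+Z'\in E_e\mid X)\ge1/8$. The expectation of this sum is at most $N\rho$, and Markov's inequality finishes the proof.
\end{proof}

\subsection{Diagonal scaling}

In this subsection and the next, $M$ is a deterministic matrix with $\|M\|\le L$, and $G$ has depth $D<\infty$. We fix $\eta\in(0,1]$ and assume that
\begin{equation}\label{eq:stable}
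M+Z\text{ is invertible whenever $Z$ is supported on $G$ and }\max_{i,j}|z_{ij}|\le\eta.
\end{equation}
Put $Q=M^{-1}$, $R=n/\eta$ and $\Lambda=4n^3RL$.

\begin{lemma}\label{lem:scaling}
There are real numbers $a_i$ $(i\in\Rows)$ and $b_j$ $(j\in\Cols)$ such that
\begin{equation}\label{eq:potential}
b_j\le a_i\ \text{ for }(i,j)\in G,\qquad|Q_{ji}|\le R\Lambda^{b_j-a_i}\ \text{ for all }i,j.
\end{equation}
\end{lemma}

\begin{proof}
Form a directed graph on $V$. It has an arc $j\to i$ of length $0$ for each $(i,j)\in G$, and an arc $i\to j$ of length $\log_\Lambda(|Q_{ji}|/R)$ whenever $Q_{ji}\ne0$. Suppose that no cycle has positive length. Assign to each vertex the greatest length of a path ending there, allowing the empty path. These numbers satisfy \eqref{eq:potential}.

It remains to rule out a simple cycle $j_1\to i_1\to j_2\to\dots\to j_\ell\to i_\ell\to j_1$ of positive length. For such a cycle, with indices modulo $\ell$, we have $\prod_s|Q_{j_si_{s-1}}|>R^\ell$. So there is a vector $x$ with support $\{i_1,\dots,i_\ell\}$ such that
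\[
|Q_{j_si_{s-1}}x_{i_{s-1}}|\ge R|x_{i_s}|\qquad\text{for all }s.
\]
Give the coordinates of $x$ independent uniform phases, and let $v=Qx$. An open disc of radius $1/n$ covers at most a fraction $\arcsin(1/n)/\pi\le1/2n$ of the unit circle. Using the phase of $x_{i_{s-1}}$, we see that $|v_{j_s}|<R|x_{i_s}|/n$ has probability at most $1/2n$. Hence some choice of phases gives $|v_{j_s}|\ge R|x_{i_s}|/n$ for all $s$.

Let $Z$ have the entries $-x_{i_s}/v_{j_s}$ at the positions $(i_s,j_s)\in G$, and zeros elsewhere. Its entries have modulus at most $n/R=\eta$, and $(M+Z)v=x-x=0$. This contradicts \eqref{eq:stable}.
\end{proof}

\subsection{Bounding the range of the scaling}

\begin{proposition}\label{prop:det}
Under \eqref{eq:stable} we have $\|M^{-1}\|\le\Lambda^{3D+1}$.
\end{proposition}

\begin{proof}
Take $a,b$ from Lemma \ref{lem:scaling}, and put $U(t)=\{j:b_j\ge t\}$ and $W(t)=\{i:a_i\ge t\}$.

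\emph{Step 1: Level sets.} We claim that for all real $t$,
\begin{equation}\label{eq:levels}
|U(t)|\le|N(U(t))|\le|W(t)|\le|U(t-1)|.
\end{equation}
The first inequality holds because $G$ has a perfect matching. The second holds because $N(U(t))\subseteq W(t)$. If the third fails, there is a unit vector $x$ supported on $W(t)$ such that $Qx$ vanishes on $U(t-1)$. For $i\in W(t)$ and $j\notin U(t-1)$ we have $|Q_{ji}|\le R/\Lambda$. Thus $1=\|MQx\|\le LnR/\Lambda<1$, which is absurd.

\emph{Step 2: Clusters.} Let $t_1=\max_jb_j$. Let $t_{s+1}$ be the largest value of $b$ that is less than $t_s-1$, for as long as there is one. By \eqref{eq:levels},
\[
|U(t_{s+1})|>|U(t_s-1)|\ge|N(U(t_s))|.
\]
So the sets $U(t_s)$ form a chain as in Definition \ref{def:depth}, and there are at most $D$ numbers $t_s$. Every $b_j$ lies in one of the intervals $[t_s-1,t_s]$. Hence the set
\[
\Omega=\bigcup_j\,[b_j,b_j+2]
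\]
has measure at most $3D$. Also, \eqref{eq:levels} shows that the decreasing rearrangements of $a$ and $b$ satisfy $b_{(m)}\le a_{(m)}\le b_{(m)}+1$ for each $m$. Therefore every $a_i$ lies in $\Omega$, and each component of $\Omega$ contains equally many of the $a_i$ and of the $b_j$.

\emph{Step 3: Closing the gaps.} Let $h(t)\in[0,3D]$ be the measure of $\Omega\cap(-\infty,t]$. For a matrix $Y$, define two scalings by
\[
Y^\sharp_{ij}=\Lambda^{b_j-a_i}Y_{ij},\qquad Y^\flat_{ij}=\Lambda^{h(b_j)-h(a_i)}Y_{ij}.
\]
Let $M_0$ be obtained from $M$ by setting the $(i,j)$ entry to zero whenever the component of $a_i$ lies strictly to the right of the component of $b_j$. For those entries $a_i-b_j\ge h(a_i)-h(b_j)\ge1$. So
\begin{equation}\label{eq:pert}
\|M^\sharp-M_0^\sharp\|,\ \|M^\flat-M_0^\flat\|\le\frac{nL}\Lambda=\frac1{4n^2R}.
\end{equation}
By \eqref{eq:potential}, the entries of $(M^\sharp)^{-1}$ have modulus at most $R$, so $s_n(M^\sharp)\ge1/nR$. By \eqref{eq:pert}, $M_0$ is invertible and $\|(M_0^\sharp)^{-1}\|\le2nR$.

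By Step 2, $M_0$ is block triangular with square diagonal blocks, indexed by the components of $\Omega$. Consequently $(M_0^{-1})_{ji}$ can be nonzero only if $b_j$ lies in the same component as $a_i$ or in one to its left. In either case $h(a_i)-h(b_j)\le a_i-b_j$. So each entry of $(M_0^\flat)^{-1}$ is at most the corresponding entry of $(M_0^\sharp)^{-1}$ in modulus, and $\|(M_0^\flat)^{-1}\|\le2n^2R$.

Using \eqref{eq:pert} once more, we get $\|(M^\flat)^{-1}\|\le4n^2R\le\Lambda$. Undoing the scaling costs a factor of at most $\Lambda^{3D}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:depth}}

For (a), condition on the entries outside $G$. The determinant is then a polynomial in the $N=|G|\le n^2$ remaining entries, of degree at most one in each. It is nonzero, because the monomial of a perfect matching of $G$ has coefficient $\pm1$. By Lemma \ref{lem:tube}, condition \eqref{eq:stable} holds with $\eta=\tau/2n^2$ except with probability $8n^2\rho$. For this $\eta$ we have $\Lambda=8n^6L/\tau$, so Proposition \ref{prop:det} gives (a).

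For (b), take a chain $U_1\subseteq\dots\subseteq U_\ell$ as in Definition \ref{def:depth}, and fix $j_0\in U_1$. Since $|N(U_{s-1})|\le|U_s|-1$, we can greedily construct an injection $\iota:N(U_{\ell-1})\to\Cols$ such that
\[
\iota(N(U_{s-1}))\subseteq U_s\setminus\{j_0\}\qquad(1\le s\le\ell).
\]
Let $B$ have the entry $L$ at each position $(i,\iota(i))$, and zeros elsewhere. Then $\|B\|\le L$, the column $j_0$ of $B$ is zero, and $L^{-2}BB^*$ is the coordinate projection onto $N(U_{\ell-1})$.

Let $Y$ be supported on $G$. Let $v_1$ be the coordinate vector at $j_0$, and put $v_{s+1}=-L^{-2}B^*Yv_s$ for $1\le s<\ell$. By induction, $v_{s+1}$ is supported on $U_{s+1}\setminus\{j_0\}$, and
\[
Bv_{s+1}=-Yv_s,\qquad\|v_{s+1}\|\le(\|Y\|/L)^s.
\]
The vector $v=v_1+\dots+v_\ell$ has coordinate $1$ at $j_0$, and $(Y+B)v=Yv_\ell$ by telescoping. Hence $s_n(Y+B)\le\|Yv_\ell\|\le L(\|Y\|/L)^\ell$. \qed

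\subsection{Proof of Corollary \ref{cor:B}}

Fix $\gamma'\in(1,\gamma)$. By Markov's inequality, the event $\mathcal B=\{\|X\|_\HS\le n^{\gamma'}\}$ has probability at least $1-n^{2-2\gamma'}$.

Suppose that $D(G_K)\le K$ for all large $n$. On $\mathcal B$ we have $\|A\circ X+B\|\le2n^\gamma$ whenever $\|B\|\le n^\gamma$. Apply Theorem \ref{thm:depth}(a) to $G_K$ with $L=2n^\gamma$, $\tau=n^{-K-3/\kappa}$ and $\rho=O(n^{-3})$. This gives \eqref{eq:QB} with $\alpha=\min(1,2\gamma'-2)$ and some $\beta$ depending on $K,\kappa,\gamma$.

Conversely, suppose that no such constant exists. Then for each positive integer $K$ there are infinitely many $n$ with $D(G_K)>K$. For these $n$, let $B$ be given by Theorem \ref{thm:depth}(b) with $G=G_K$, $\ell=K$ and $L=n^\gamma$. On $\mathcal B$, the part of $A\circ X$ supported on $G_K$ has norm at most $n^{\gamma'}$, and the remainder has norm at most $n^{\gamma'-K}$. So with probability $1-o(1)$,
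\[
s_n(A\circ X+B)\le n^{\gamma-K(\gamma-\gamma')}+n^{\gamma'-K}.
\]
As $K$ is arbitrary, \eqref{eq:QB} fails for all $\alpha,\beta>0$. \qed

\begin{thebibliography}{99}

\bibitem{AG} M. Aizenman and G. Grimmett. Strict monotonicity for critical points in percolation and ferromagnetic models. \emph{J. Stat. Phys.} 63 (1991), 817--835.

\bibitem{BVW} J. Bourgain, V. Vu and P. M. Wood. On the singularity probability of discrete random matrices. \emph{J. Funct. Anal.} 258 (2010), 559--603.

\bibitem{Cook17} N. Cook. On the singularity of adjacency matrices for random regular digraphs. \emph{Probab. Theory Related Fields} 167 (2017), 143--200.

\bibitem{Cook} N. Cook. Lower bounds for the smallest singular value of structured random matrices. \emph{Ann. Probab.} 46 (2018), 3442--3500. arXiv:1608.07347.

\bibitem{Dem} J. Demmel. The probability that a numerical analysis problem is difficult. \emph{Math. Comp.} 50 (1988), 449--480.

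\bibitem{Doy} J. Doyle. Analysis of feedback systems with structured uncertainties. \emph{IEE Proc. D} 129 (1982), 242--250.

\bibitem{Edm} J. Edmonds. Systems of distinct representatives and linear algebra. \emph{J. Res. Nat. Bur. Standards} 71B (1967), 241--245.

\bibitem{GKK} A. Goel, M. Kapralov and S. Khanna. Perfect matchings via uniform sampling in regular bipartite graphs. \emph{ACM Trans. Algorithms} 6 (2010). arXiv:0811.2457.

\bibitem{Hal} G. Hal\'asz. Estimates for the concentration function of combinatorial number theory and probability. \emph{Period. Math. Hungar.} 8 (1977), 197--211.

\bibitem{Han} Y. Han. The circular law for non-Hermitian random band matrices: optimal bandwidth, periodic profile and discrete law. arXiv:2609.01295.

\bibitem{HS} Y. Han and Z. Song. A new second-moment method for spectral measures of inhomogeneous non-Hermitian random matrices. arXiv:2611.25547.

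\bibitem{HKS} Z. Hunter, M. Kwan and L. Sauermann. Exponential anticoncentration of the permanent. arXiv:2509.22577.

\bibitem{KKS} J. Kahn, J. Koml\'os and E. Szemer\'edi. On the probability that a random $\pm1$-matrix is singular. \emph{J. Amer. Math. Soc.} 8 (1995), 223--240.

\bibitem{KS} D. Karger and C. Stein. A new approach to the minimum cut problem. \emph{J. ACM} 43 (1996), 601--640.

\bibitem{KL} F. Koehler and P. K. Leung. Anticoncentration of the permanent in Ginibre ensembles. arXiv:2607.20329.

\bibitem{Kom} J. Koml\'os. On the determinant of $(0,1)$ matrices. \emph{Studia Sci. Math. Hungar.} 2 (1967), 7--21.

\bibitem{LTV} G. Livshyts, K. Tikhomirov and R. Vershynin. The smallest singular value of inhomogeneous square random matrices. \emph{Ann. Probab.} 49 (2021), 1286--1309.

\bibitem{Mad} W. Mader. Existenz $n$-fach zusammenh\"angender Teilgraphen in Graphen gen\"ugend grosser Kantendichte. \emph{Abh. Math. Sem. Univ. Hamburg} 37 (1972), 86--97.

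\bibitem{RV} M. Rudelson and R. Vershynin. The Littlewood--Offord problem and invertibility of random matrices. \emph{Adv. Math.} 218 (2008), 600--633.

\bibitem{RZ} M. Rudelson and O. Zeitouni. Singular values of Gaussian matrices and permanent estimators. \emph{Random Structures Algorithms} 48 (2016), 183--212.

\bibitem{Rum} S. Rump. Theorems of Perron--Frobenius type for matrices without sign restrictions. \emph{Linear Algebra Appl.} 266 (1997), 1--42.

\bibitem{SST} A. Sankar, D. Spielman and S.-H. Teng. Smoothed analysis of the condition numbers and growth factors of matrices. \emph{SIAM J. Matrix Anal. Appl.} 28 (2006), 446--476.

\bibitem{SSZ} R. Shah, N. Srivastava and E. Zeng. Sparse pseudospectral shattering. Preprint, 2024.

\bibitem{TV06} T. Tao and V. Vu. On random $\pm1$ matrices: singularity and determinant. \emph{Random Structures Algorithms} 28 (2006), 1--23.

\bibitem{TV08} T. Tao and V. Vu. Random matrices: the circular law. \emph{Commun. Contemp. Math.} 10 (2008), 261--307.

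\bibitem{Tik20} K. Tikhomirov. Singularity of random Bernoulli matrices. \emph{Ann. of Math.} 191 (2020), 593--634.

\bibitem{Tik23} K. Tikhomirov. On pseudospectrum of inhomogeneous non-Hermitian random matrices. arXiv:2307.08211.

\end{thebibliography}

\end{document}
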